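\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\form[1]{\langle #1\rangle}
\DeclareMathOperator\Homeo{Homeo}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\Per{Per}
\DeclareMathOperator\col{col}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title{Finitely presented chain groups and computable left orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated group embeds into a finitely presented minimal chain group if and only if it has a computable left order. The chain group can then be taken to be a $3$--chain group which contains the given group in its simple commutator subgroup. We deduce that every such group embeds into a finitely presented simple group of homeomorphisms of the circle. Without finite presentability, a minimal $3$--chain group can be found for every countable left--orderable group.
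\end{abstract}
\maketitle

\section{Introduction}
Let $f_1,\dots,f_n\in\Homeo^+(\R)$ satisfy $f_i(x)\ge x$. Suppose that their supports are open intervals, ordered from left to right, such that consecutive ones overlap without being nested and all other pairs are disjoint. Following Kim, Koberda and Lodha~\cite{KKL}, we call $\form{f_1,\dots,f_n}$ an \emph{$n$--chain group} if each $\form{f_i,f_{i+1}}$ is isomorphic to Thompson's group $F$. It is \emph{minimal} if every orbit in its support is dense there.

It is shown in~\cite{KKL} that minimal chain groups have simple commutator subgroups, and that an $n$--generated subgroup of $\Homeo^+(\R)$ embeds into a minimal $(n+2)$--chain group. That construction gives no control over relations. Here we determine exactly when the chain group can be finitely presented.

\subsection{Main results}
A left order on a finitely generated group is \emph{computable} if an algorithm decides whether a word in the generators is positive, trivial or negative.

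\begin{thm}\label{t:main}
For a finitely generated group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ has a computable left order.
\item $G$ embeds into the commutator subgroup of a finitely presented minimal $3$--chain group.
\item $G$ embeds into a recursively presented minimal chain group.
\end{enumerate}
\end{thm}

The number $3$ is optimal, since every $2$--chain group is $F$. Condition (1) is strictly stronger than left--orderability together with a solvable word problem, by an example of Darbinyan~\cite{Dar}.

\begin{thm}\label{t:circle}
Every finitely generated group with a computable left order embeds into a finitely presented simple subgroup of $\Homeo^+(S^1)$.
\end{thm}

If finite presentability is not required, the improvement from $n+2$ to $3$ is much easier and needs no hypothesis.

\begin{thm}\label{t:count}
Every countable subgroup of $\Homeo^+(\R)$ embeds into the commutator subgroup of a minimal $3$--chain group.
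\end{thm}

\subsection{Notes and references}
\subsubsection{Earlier embedding theorems}
Bludov and Glass~\cite{BG} proved orderable versions of the Higman and Boone--Higman theorems. In the latter, the simple group is only a subgroup of the finitely presented one. Darbinyan and Steenbock~\cite{DS} embedded every countable left--ordered group into a finitely generated simple left--ordered group, preserving computability of the order. The Boone--Higman conjecture itself was recently proved by OpenAI~\cite{OA1,OA2}. The simple groups obtained there contain Thompson's group $V$, and so they act faithfully on neither the line nor the circle. Finitely presented simple groups acting on the line were found by Hyde and Lodha~\cite{HL}. We do not know whether the circle can be replaced by the line in Theorem~\ref{t:circle}.

\subsubsection{The method}
We place $G$ in a base group $B$, and place $B$ in a self--similar group $L$. Some generators of $L$ draw the space--time diagram of a machine which prints the relators of $L$ itself. Finitely many relations then force all the printed ones, once $L$ is combined with a Higman--Thompson group.

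The use of Kleene's recursion theorem together with control of word length is the central idea of~\cite{OA1}, where it is carried out for monoids and algebras. Our realization by homeomorphisms is different. Section~\ref{s:fp} follows the pattern of Scott~\cite{Sco} and Nekrashevych~\cite{Nek}, and finite germ extensions~\cite{BHM} are close relatives of our groups. A generic computable action of $G$, similar in spirit to that of Section~\ref{s:base}, appears in~\cite{DS}. We also use Mather's infinite repetition trick~\cite{Mat}, the commutator trick of Neumann and Hall, and the arithmetic coding of machines due to Minsky and Conway~\cite{Con}.

\section{Preliminaries}
Groups act on the left, and $[g,h]=ghg^{-1}h^{-1}$. We abbreviate ``recursively enumerable'' to r.e.

\subsection{Cones and the group $F_4$}
Points of $I=[0,1]$ are written in base $4$, and an \emph{address} is an infinite sequence of digits. A finite word $u$ defines the affine map $\xi\mapsto u\xi$ onto the \emph{cone} $uI$. A cone is \emph{interior} if it avoids $0$ and $1$. Cones are called \emph{disjoint} if their interiors are. For $g\in\Homeo^+(I)$ and an increasing embedding $\phi\colon I\to I$, let $g^\phi$ be $\phi g\phi^{-1}$ extended by the identity. We write $g^{(u)}$ for this \emph{copy} of $g$ when $\phi(\xi)=u\xi$.

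Points of $\Z[1/4]$ are \emph{adic}, and the \emph{class} of such a point is its image in $\Z[1/4]/3=\Z/3$. Let $\cA$ be the group of maps $x\mapsto4^kx+q$ with $q$ adic. A map is \emph{PL} if it is piecewise in $\cA$ with finitely many breakpoints, all adic. A \emph{chart} is a PL embedding $I\to I$.

The PL homeomorphisms of $I$ form the finitely presented group $F_4$, and those of any adic interval form a group isomorphic to $F_4$. Two adic intervals are PL homeomorphic exactly when their lengths have the same class~\cite{BS,Br87}. So $F_4$ preserves classes, and this is the only obstruction to extending increasing PL maps between interior intervals to elements of $F_4$.

\begin{lem}\label{l:shrink}
Let $\Gamma$ be generated by $F_4$ and the copies, on all interior cones, of finitely many homeomorphisms. For an adic interval $J$, let $\Gamma(J)$ be generated by the PL maps supported in $J$ and those copies whose cones lie in the interior of $J$. Then $\Gamma(J)$ is finitely generated. It contains every $g\in\Gamma$ supported in a compact subset of the interior of $J$.
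\end{lem}
\begin{proof}
The PL group of $J$ has three orbits of cones in the interior of $J$, which gives finite generation. Write $g$ as a product of $F_4$--conjugates of copies and one element of $F_4$. The last factor is compactly supported in $(0,1)$, since $g$ and the other factors are. Conjugate by an element of $F_4$ which is trivial on $\supp g$ and moves the supporting intervals of all factors into the interior of $J$. This does not change $g$, and each factor now lies in $\Gamma(J)$.
\end{proof}

\subsection{Chain groups}
The \emph{standard} copy of $F$ in $\Homeo^+(\R)$ is generated by $a(x)=x+1$ and by the map $b$ which equals $x$, $2x$ and $x+1$ on $(-\infty,0]$, $[0,1]$ and $[1,\infty)$ respectively. A group is \emph{CO--transitive} if it can move any compact set into any nonempty open set. We use three facts from~\cite{KKL}.
\begin{enumerate}
\item[(C1)] If $\supp g\subseteq(1/4,1/2)$, then $\form{a,b,g}$ is a minimal $3$--chain group (Lemmas 4.2 and 4.4).
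\item[(C2)] Let $C$ be a minimal chain group with support $\R$. Its proper quotients are abelian, and $C'$ is compactly supported and CO--transitive. On any compact set, each element of $C$ agrees with an element of $C'$ (Theorem 1.3, Lemmas 2.6 and 3.6).
\item[(C3)] A CO--transitive group of compactly supported homeomorphisms of $\R$ has a simple commutator subgroup (Lemma 2.5).
\end{enumerate}

\begin{lem}\label{l:comm}
Let $E$ act on an open interval, with $E'$ compactly supported, and let $g_1,\dots,g_k$ be supported in pairwise disjoint compact intervals $J_1,\dots,J_k$. Suppose that for every compact set $Z$:
\begin{itemize}
\item each element of $E$ agrees on $Z$ with a compactly supported element of $E$;
\item for each $i$, some element of $E$ is trivial on $J_i$ and moves the other $J_j$ off $Z$.
\end{itemize}
Then $\form{E,g_1\cdots g_k}$ contains $\form{E,g_1,\dots,g_k}'$.
\end{lem}
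\begin{proof}
Let $M$ consist of the compactly supported elements of $\form{E,g_1\cdots g_k}$. For each $i$ and $Z$, it contains $g_ig'$ for some $g'$ supported off $Z\cup J_i$. Hence $g_i$ normalizes $M$. Also $[f,g_i]\in M$ for $f\in E$, since $f$ may be assumed compactly supported. So $M$ is normal in $\form{E,g_1,\dots,g_k}$ and contains the commutators of its generators.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:count}]
By~\cite[Theorem 1]{DS}, the group embeds into a finitely generated simple left--orderable group $H$. Realize $H$ with compact support in $\R$. Conjugate its generators by elements of $F$ into disjoint subintervals of $(1/4,1/2)$, and let $g$ be the product of these conjugates. By Lemma~\ref{l:comm}, the group $C=\form{a,b,g}$ contains $H'=H$, so $H\le C'$. Now apply (C1).
\end{proof}

\section{A base group}\label{s:base}
From now on $G$ is finitely generated and has a computable left order. Let $Z_2\subseteq I$ be the set of points whose expansion contains infinitely many digits $2$.

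\begin{prop}\label{p:base}
There is a finitely generated group $B$ with $F_4\le B\le\Homeo^+(I)$ such that $G$ embeds into $B'$ and the following hold.
\begin{enumerate}
\item The set of relators of $B$ is r.e.
\item Elements of $B$ preserve $Z_2$, are PL near every point outside $Z_2$, and preserve classes.
\item For each chart $\phi$, the elements of $B$ supported in $\phi(I)$ form the group $B^\phi$.
\item If $h\in B$ fixes an adic point $p$, then $h$ is a product of elements of $B$ supported in $[0,p]$ and in $[p,1]$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\cC\subseteq Z_2$ be the Cantor set of points
\[0.\,2\,s_1\,2\,s_1s_2\,2\,s_1s_2s_3\,2\cdots,\qquad s_i\in\{0,1\}.\]
These points are irrational, and any tail of the expansion determines both the sequence $(s_i)$ and its own position. Hence
\begin{equation}\label{e:trans}
\alpha(\cC)\cap\cC=\varnothing\quad\text{for }1\ne\alpha\in\cA.
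\end{equation}
The bounded gaps of $\cC$ form a computable dense order without endpoints. By back and forth, we identify it computably with the lexicographic order on $G\times\mathbb Q$. Thus $G$ permutes the gaps freely.

For each gap $U$, computably choose an increasing homeomorphism $\psi_U\colon\R\to U$ which is PL on compact adic intervals and sends $0$ to a point of class $0$. Let $g\in G$ act on $U$ by $\psi_{gU}\psi_U^{-1}$, and trivially outside the convex hull of $\cC$. This embeds $G$ into $\Homeo^+(I)$. Let $B_1$ be generated by $F_4$ and the copies of $G$ on interior cones.

Choose $y\in F_4$ which agrees with $\xi\mapsto222\xi$ on the cone $2I$. The images of $J=[1/2,y^2(1/2)]$ under nonnegative powers of $y^2$ tile $[1/2,\omega)$, where $\omega=2/3=0.222\cdots$. Define a homomorphism on $B_1(J)$ by
\[\Per(k)=\prod_{n\ge0}y^{2n}ky^{-2n}.\]
Let $B$ be generated by $B_1$ and the copies of $\Per(B_1(J))$ on interior cones. It is finitely generated by Lemma~\ref{l:shrink}. It contains $\Per(B_1(J))$ itself, which is compactly supported. Since $k=[\Per(k),y^2]$, a copy of $G$ lies in $B'$.

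The generators preserve classes, as well as the subsets $\cA\cC$ and $\cA\omega$ of $Z_2$, and they are locally PL elsewhere. This gives (2). An element supported in $\phi(I)$ can be multiplied by a PL map so as to be trivial near the ends of $\phi(I)$. So (3) follows from Lemma~\ref{l:shrink}.

For (4), say that $h$ \emph{splits} if for every adic $p$ we have $h=fh_-h_+$, where $f\in F_4$ and $h_-,h_+\in B$ are supported in $[0,p]$ and $[p,1]$. This property passes to products, and it implies (4).

Let $h\in B_1$. Multiplying by an element of $F_4$, we may assume that $h$ is trivial near $0$, $p$ and $1$. Write $h=h_-h_+$ as a homeomorphism. After a conjugation, $p>3/4$ and $h_-$ is supported in the interior of $20I$. Take $y'\in F_4$ supported in $[0,p]$ and equal to $y$ on $20I$. Then $\delta=[h,y']=h_-\cdot yh_-^{-1}y^{-1}$ lies in $B_1(J)$ by Lemma~\ref{l:shrink}, and
\[h_-=\Per(\delta)\cdot y\Per(\delta)y^{-1}\in B.\]
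So $h$ splits. A copy of $\Per(k)$ is the product of an element of $B_1$ and an element supported on one side of a given $p$, so it splits too.

For (1), we show that a trivial word $w$ has a finite certificate near each point $x$. Compactness then gives a finite certificate on $I$. We use one--sided neighborhoods at adic points, and note that the generators are computable on adic points.

Suppose first that the trajectory of $x$ under the letters of $w$ avoids the point $\omega$ of each copy of $\Per(k)$ as it is applied. Near $x$, we can then rewrite $w$ as a composition of elements of $\cA$ and of elements of $G$ applied at points of $\cC$. By~\eqref{e:trans}, the affine map between two consecutive elements of $G$ is the identity. So we obtain a verifiable expression $w=\alpha g\alpha'$ on an interval around $x$, with $\alpha,\alpha'\in\cA$, where $g=1$ or $\alpha'(x)\in\cC$. Since $w$ is trivial, \eqref{e:trans} and the freeness of the action on gaps give $g=1$ and $\alpha\alpha'=1$. This can be checked.

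Otherwise $x\in\cA\omega$. Near $x$, up to an affine conjugacy, $w$ is a product of maps $\Per(k)$ and homotheties centered at $\omega$. All of these commute with $y^2$ near $\omega$. So it suffices to certify $w$ on one fundamental interval on each side of $x$, where the first case applies.
\end{proof}

\section{A group which prints its own relators}\label{s:machine}
The groups in this section depend on an integer $e\ge0$. It will be fixed by the recursion theorem.

\subsection{Layered homeomorphisms}
Let $D$ be the set of finite words in the digits $0$ and $3$. For $d\in D$, call $d1I$ a \emph{node} and $d2I$ a \emph{leaf}, and order $D$ by the positions of the nodes. A homeomorphism $g$ is \emph{layered} if there is an increasing permutation $d\mapsto g\cdot d$ of $D$ with
\[g(d1\xi)=(g\cdot d)\,1\,g|_d(\xi),\qquad g(d2\xi)=(g\cdot d)\,2\,g\|_d(\xi).\]
We call $g|_d$ and $g\|_d$ the node and leaf \emph{sections}.

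In this section and the next, $F$ is the group of layered elements of $F_4$ with trivial sections. It acts on $D$ as Thompson's group acts on the dyadic rationals. It is generated by $\sigma$ and $\tau=\sigma^{(3)}$, where $\sigma$ replaces the prefixes $0,30,33$ by $00,03,3$. The stabilizer of the empty word $\varnothing\in D$ is the maximal subgroup $F^{(0)}\times F^{(3)}$. Put
\[\lambda(g)=\prod_{j\ge0}g^{(0^j3)},\qquad\rho(g)=\prod_{t\ge0}g^{(3^t0)}.\]

We use the alphabet $X=\{\sigma,\tau,\eta,\kappa\}$, with $\eta$ and $\kappa$ to be defined, and the lists
\begin{align*}
Y_0&=\{\sigma^{(0)},\tau^{(0)},\sigma^{(3)},\tau^{(3)}\}\cup\{x^{(1)}:x\in X\},\\
Y_1&=\{\sigma,\tau\}\cup\{x^{(1)}:x\in X\}\cup\lambda(Y_0).
\end{align*}
The element $\kappa$ will be a product $\prod_{s\in S}s^{(d_s)}$ over a finite list $S\supseteq Y_1\cup\rho(Y_1)$. The four members $\rho\lambda(x^{(1)})$ of $S$ receive the words $d_s=0^k30$ with $1\le k\le4$. The other members receive distinct words $30^k30$ with $k\ge1$.

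Fix noncommuting $y,z\in F$ supported in $03I$, and let $\eta=\sigma^ey\sigma^{-e}$. Then $[\sigma^{-n}\eta\sigma^n,z]$ equals $[y,z]$ if $n=e$, and is trivial otherwise. Since $F'$ is simple, each $f\in F'$ is a product of conjugates of $[y,z]^{\pm1}$. So there are words $f\form n$, computable from $n$ and independent of $e$, which represent $f$ if $n=e$ and $1$ otherwise.

For $s=\rho\lambda(x^{(1)})$, choose $f_x\in F'$ which is supported in $0I$, maps $d_sI$ affinely onto $d_s3I$, and is trivial on the other three special cones. Then $[\kappa,f_x]=\lambda(x^{(1)})^{(d_s0)}$. Conjugating $[\kappa,f_x\form n]$ by a fixed element of $F$, we get words $x\form n$ over $X^{\pm1}$ with
\begin{equation}\label{e:select}
x\form e=\lambda(x^{(1)})^{(03)},\qqu\ x\form n=1\quad(n\ne e).
\end{equation}
For a word $r$ over $X^{\pm1}$, let $r\form n$ be obtained by substituting $x\form n$ for each $x$.

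\subsection{The machine}
Let $W_0,W_1,\dots$ be the standard list of r.e.\ sets of words over $X^{\pm1}$. Fix a register machine which runs forever and prints $r\form n$, followed by an end mark $\sharp$, for each pair $(n,r)$ with $r\in W_n$. \emph{This machine does not depend on $e$.}

Code its state and registers by the exponents of finitely many odd primes in an integer $n$, ignoring the power of $2$. Let $m$ be the product of these primes. The residue of $n$ modulo $m$ determines the symbol printed, if any. It also determines integers $p>q$, with $q\mid n$, such that $pn/q$ codes the next configuration. The initial code $n_0$ is a fixed integer times a power of $2$ congruent to $1$ modulo $m$. This power will be chosen large in terms of $e$, which does not affect the sequence of residues.

We draw the run in the quadrant of pairs $(t,h)$ of \emph{time} and \emph{height}. Put $T=t+n_0$. The picture consists of the \emph{floor} $h=0$, the \emph{lower wall} $h=T$, the \emph{upper wall} $h=2T$, and a \emph{head}. A \emph{round} begins with the head on the upper wall at $T=n$, and proceeds as follows.
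\begin{enumerate}
\item The head keeps its height and counts time modulo $m$, until it meets the lower wall at $T=2n$. It now knows $n$ modulo $m$, which we call the \emph{type} of the round, and it prints the corresponding symbol.
\item If the symbol is $\sharp$, the head descends one unit per step until it meets the floor at $T=4n$. It then rises two units per step until it meets the lower wall at $T=8n$.
\item The head rises two units per step, with $q$ extra units at every $(p-q)$th step, until it meets the upper wall.
\end{enumerate}
The last meeting is exact, and occurs at $T=2pn/q$ or $T=8pn/q$. So the next round simulates the next configuration. The head has a finite set $\Theta$ of states, independent of $e$. Each state watches one of the three lines. The state, and whether the head is on that line, determine the next state, the displacement and the symbol printed.

Let $u_t$ be the word formed by the letters of $X^{\pm1}$ printed before time $t$, and let $g_t$ be its part after the last $\sharp$. Letters are printed at least $n_0$ steps apart, and not before time $n_0$. Hence
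\begin{equation}\label{e:far}
g_t\text{ nonempty}\ \Longrightarrow\ t\ge n_0,\quad\text{the head has height}\ge t,\quad|g_t|\le t/n_0.
\end{equation}

A \emph{window} of radius $R$ is the restriction of the picture, including the states of the head, to a square of radius $R$.

\begin{lem}\label{l:window}
Given $e$, $n_0$, $R$ and $t_1$, one can compute finitely many windows of radius $R$ centered at times $\ge t_1$, such that every window of radius $R$ centered at a time $\ge t_1$ is a translate of one of them.
\end{lem}
\begin{proof}
The path of the head consists of periodic legs, whose lengths tend to infinity and which approach and leave the lines at linear rates. So in a late round, each window either misses the head, or is a translate of a window within distance $O(R)$ of a turning point. Such a neighborhood of a turning point depends only on the type of the round.

After some round $k_0$, only those types occur which occur infinitely often. The number $k_0$ and the set of these types are finite data independent of $e$, and we build them into the algorithm. Run the machine past round $k_0$ and time $t_1$, until the legs are long compared with $R$, and then until each recurrent type has occurred again. All windows have then appeared.
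\end{proof}

\subsection{The groups $K$ and $L$}
The \emph{cell} $(t,h)$ is the cone $3^t0\,0^{h+1}3I$, and \emph{column} $t$ is the cone $3^t0I$. Conjugation by $\rho(\sigma)$ raises cells by one unit. Fix $\gamma\in F'$ moving $\varnothing$, and $\mu\in F^{(0)}\times F^{(3)}$ not commuting with $\gamma$.

Let $M_0$, $M_1$ and $M_2$ be the products of the copies of $\mu$ on the cells of the floor, the lower wall and the upper wall respectively. Thus $M_0=\rho(\mu^{(03)})$. For $\theta\in\Theta$, let $V_\theta$ be the product, over all times $t$ at which the head is in state $\theta$, of the copy of
\[v_t=(u_t^{(1)})^{-1}\,\gamma\,u_t^{(1)}\]
on the cell of the head. Put
\[S_*=\rho(Y_1)\cup\{M_1,M_2\}\cup\{V_\theta:\theta\in\Theta\},\qquad S=Y_1\cup S_*\cup\{h^{(2)}\},\]
where $h$ ranges over a finite generating set of $B$. This completes the definition of $\kappa$.

The definitions are circular only through the node sections, which are explicit words over $X^{\pm1}$. So induction on the number of digits $1$ read defines each generator as an increasing bijection of the set of addresses, and hence as a homeomorphism. Set
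\[K=\form X,\qquad L_0=\form{F,\ s^{(d_s)}:s\in S},\qquad L=\form{s^{(d)}:s\in S,\ d\in D}.\]
Then $K\le L_0\le L$ and $L^{(03)}\le L_0$. The group $L$ is finitely generated, because $F$ has four orbits of cones $dI$. It consists of layered elements with node sections in $K$ and leaf sections in $B$, and it contains $L^{(d)}$, $K^{(d1)}$ and $B^{(d2)}$ for all $d\in D$. By Lemma~\ref{l:comm} we have $L_0'\le K$. Hence
\begin{equation}\label{e:rel}
L_0\text{ is presented by the relators of $K$ and finitely many others.}
\end{equation}

We now express the motion of the head by words. The group $F$ is generated by $\gamma$ and $F^{(0)}\times F^{(3)}$, and $\gamma$ lies in the normal closure of $[\gamma,\mu]$. So there is a word $E(v,v')$ with $E(\gamma,\mu)=\gamma$, which is a product of conjugates of $[v,v']^{\pm1}$ by words in $v$ and in constants from $F^{(0)}\times F^{(3)}$. These constants and $\mu$ commute with $u_t^{(1)}$, so
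\[E(v_t,\mu)=v_t,\qquad E(v_t,1)=E(1,\mu)=E(1,1)=1.\]
When $E$ is applied to members of $S_*$, we replace each constant $y$ by $\rho\lambda(y)$.

If the state $\theta$ watches line $i$, put
\[V_\theta^{\rm on}=E(V_\theta,M_i),\qquad V_\theta^{\rm off}=V_\theta(V_\theta^{\rm on})^{-1}.\]
These are the parts of $V_\theta$ on and off that line. Define an endomorphism $\Phi$ of the free group on $S_*$ as follows. It fixes $\rho(Y_1)$, conjugates $M_i$ by $\rho(\sigma)^i$ for $i=1,2$, and satisfies
\[\Phi(V_{\theta'})=\prod\rho(\sigma)^k\,\rho\lambda(x^{(1)})^{-1}\,V_\theta^\epsilon\,\rho\lambda(x^{(1)})\,\rho(\sigma)^{-k}.\]
The product is over all transitions $(\theta,\epsilon)$ leading to $\theta'$. Here $k$ is the displacement, and $x$ is the letter printed, with $x=1$ if there is none.

Let $\col$ be the homomorphism to the free group on $Y_1$ which sends $\rho(y)$ to $y$, and sends $M_i$ and $V_\theta$ to words for their restrictions to column $0$. These restrictions lie in $F$.

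\begin{lem}\label{l:col}
For $s\in S_*$, the word $\col\Phi^t(s)$ represents the restriction of $s$ to column $t$. Hence $s=\col(s)^{(0)}\,\Phi(s)^{(3)}$.
\end{lem}
\begin{proof}
The word $\col\Phi^{t+1}(s)$ is obtained from $\Phi(s)$ by replacing each generator $s'$ with $\col\Phi^t(s')$. We induct on $t$ and compute cell by cell, using the identities for $E$.
\end{proof}

For later use, note that this computation needs only the relations of $F$ and the following three facts. Copies on disjoint cones commute. Elements of $F$ carry copies to copies along affine maps. Finally, $\lambda(y)=\lambda(y)^{(0)}y^{(3)}$, which shows that $\lambda(y)$ acts on the copies in a cell as $y$ does.

\begin{lem}\label{l:local}
Let $\ell\in L$, and let $\xi$ be an address without the digit $2$. Let $u$ be a sufficiently long prefix of $\xi$, which ends in $1$ if $\xi$ has infinitely many digits $1$. Then $\ell(u\zeta)=u'\ell'(\zeta)$ for some $\ell'\in L$ and some word $u'$ without the digit $2$. The word $u'$ ends in $1$ if $u$ does.
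\end{lem}
\begin{proof}
Node sections lie in $K\le L$, so we may assume that $\xi\in\{0,3\}^{\mathbb N}$. It suffices to treat generators and their inverses. A member $s$ of $S_*$ restricts to $\Phi^t(s)$ on $3^tI$, and to a word in $Y_1$ on each column. The element $\lambda(y)$ restricts to itself on $0^jI$. Near all other such addresses, the generators are prefix replacements.
\end{proof}

\subsection{Enumerating the relators}
Let $N$ be the normal closure of the printed words $r\form n$ in the free group on $X$. We regard node sections of words as words, computed letter by letter.

Each letter of $X^{\pm1}$ changes $d\in D$ by rewriting a subword of bounded length. This subword lies at the start of $d$, or follows a prefix of the form $d_s$, $d_s0^j3$, $d_s3^t0$ or $d_s3^t0^j3$. Moreover, an element of $F$ changes the length of an initial run of equal digits by a bounded amount. So there is a constant $c$, computable from $e$ and independent of $n_0$, with the following property.
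\begin{quote}
$(\dagger)$ Let $d=u3^t0^j3z$, where $u$ does not end in $3$ and $t,j>c$. Each letter sends $d$ to a word $u'3^{t'}0^{j'}3z'$ of the same shape, with $|t-t'|,|j-j'|\le c$. Also $z'=z$ and the sections at $d$ are trivial, unless the letter is $\kappa^{\pm1}$ and $u=d_s$, where $s$ is one of the $M_i$, one of the $V_\theta$, or in $\rho\lambda(Y_0)$. In that case $s^{\pm1}$ acts on $z$ through the cell $(t,j-2)$.
\end{quote}
We take $n_0\ge8c$.

\begin{lem}\label{l:algo}
There is an algorithm which, given $e$ and a word $w$ over $X^{\pm1}$, decides whether $w$ fixes $D$ pointwise. If so, it outputs:
\begin{itemize}
\item finitely many words representing exactly the leaf sections of $w$;
\item finitely many words of length at most $|w|$ which, up to conjugacy modulo $N$, are exactly the node sections of $w$.
\end{itemize}
\end{lem}
\begin{proof}
\emph{Step 1: shortening one section.} Suppose that $w\cdot d=d$, and follow $d$ around the cyclic word $w$. A step is an \emph{exit} or an \emph{entry} if some $V_\theta^{\pm1}$ moves the point off or onto the position $z=\varnothing$ in the cell of the head, at a time $t$. Such a step contributes $u_t$ or $u_t^{-1}$ to $w|_d$, respectively. Modulo $N$ we may replace $u_t$ by $g_t$. Every other step contributes one letter, or else contributes nothing and is called \emph{idle}.

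Consider an exit with $g_t$ nonempty, and put $m_t=\lfloor t/2c\rfloor$. By~\eqref{e:far}, property $(\dagger)$ applies during the next $m_t$ steps. The elements of $Y_0$, and $\mu$, fix $\varnothing$ and have trivial sections elsewhere. So these steps are idle until an entry occurs.

Suppose that an entry occurs $k\le m_t$ steps later, at a time $t'$. Then $|t-t'|\le ck$, so the joint contribution $u_{t'}^{-1}u_t$ has reduced length at most $1+ck/n_0\le k+1$. We charge it to the $k+1$ steps involved.

Suppose that no entry occurs. Then the $m_t$ idle steps are distinct, because a full turn around $w$ includes an entry. We charge $g_t$ to these steps, which is possible at rate $1/2$ since $|g_t|\le t/n_0\le m_t/2$.

Treat entries with $g_t$ nonempty in the same way, looking backwards. An idle stretch is charged either once as part of a pair, or at rate at most $1/2$ from each end. So we can compute a word of length at most $|w|$ which is conjugate to $w|_d$ modulo $N$.

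\emph{Step 2: finitely many sections suffice.} Let $\xi\in\{0,3\}^{\mathbb N}$, and let $u$ be a long prefix of $\xi$. The successive images of $uI$ under the letters of $w$ are cones. In the affine coordinates of these cones, one of the following holds.
\begin{enumerate}
\item[(a)] Every letter is the identity.
\item[(b)] Every letter is the identity or lies in $\lambda(Y_0)^{\pm1}$.
\item[(c)] Every letter is the identity, lies in $\rho(Y_1)^{\pm1}$, or is the part of some $M_i^{\pm1}$ or $V_\theta^{\pm1}$ from some time onwards.
\end{enumerate}
Case (b) occurs when $\xi$ ends in zeros, and case (c) when it ends in threes. In (c), the differences between the starting times do not depend on $u$. Let $R$ exceed the sum of $c|w|+2$ and the largest of these differences. By lengthening $u$, we require the starting times to exceed $10R$.

These conditions can be recognized. By compactness, we can therefore find a finite cover of $\{0,3\}^{\mathbb N}$ by such cones. Only finitely many elements of $D$ lie in none of them, and we treat those directly. If $w\cdot u\ne u$ for one of the cones, we are done. Otherwise, case (a) gives trivial sections. In case (b), $w$ acts as $\lambda(w')$ with $w'$ a word in $Y_0$, and $w'$ reads only boundedly many digits.

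In case (c), consider a position $3^t0\,0^jz$ in the cone, where $z$ does not begin with $0$. Along its trajectory, $j$ changes by less than $R$. The trajectory depends only on the window of radius $4R$ at the corresponding point of the picture, and on a computably bounded initial segment of $z$. So do the leaf section and the property of being fixed.

The same holds for the node section of a fixed position, up to conjugacy modulo $N$. Indeed, if $j\le2R$, then the head is met only near the floor, where the relevant words $g_t$ are empty. If $j>2R$, then exits and entries alternate, with only idle steps between an exit and the next entry. The cyclic section then involves only the quotients $u_{t'}^{-1}u_t$, which are visible in the window.

By Lemma~\ref{l:window}, a computable finite set of positions realizes all these data. Apply Step 1 to them.
\end{proof}

\begin{prop}\label{p:fixed}
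For some $e$, the set $W_e$ is exactly the set of relators of $K$. For this $e$, every printed word is trivial in $K$.
\end{prop}
\begin{proof}
Call a finite set $\mathcal W$ of words \emph{closed} if each of its members fixes $D$, has trivial leaf sections, and has all the node words output by Lemma~\ref{l:algo} in $\mathcal W$. Let $R_e$ be the union of the closed sets. By Proposition~\ref{p:base}(1), it is r.e., uniformly in $e$. The recursion theorem gives an $e$ with $W_e=R_e$.

Let $H$ be the normal closure in $K$ of $R_e$ and the printed words. By~\eqref{e:select}, a printed word is either trivial, or equal to $\lambda(r^{(1)})^{(03)}$ with $r\in R_e$. So each normal generator of $H$ fixes $D$, has trivial leaf sections, and has node sections in $H$. The same then holds for all elements of $H$. By induction on the number of digits $1$ read, $H$ fixes every address. Thus $H=1$.

In particular, $N$ is trivial in $K$. By Lemma~\ref{l:algo}, the relators of any bounded length therefore form a closed set, and so they lie in $R_e$.
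\end{proof}

We fix this $e$. When the head is on the floor, $u_t$ is a product of complete printed words, so $v_t=\gamma$. Therefore
\begin{equation}\label{e:close}
[V_\theta^{\rm on},\rho(\gamma^{(03)})]=1\quad\text{for each state $\theta$ which watches the floor.}
\end{equation}

\section{Finite presentability}\label{s:fp}
Let $\Lambda$ be generated by $F_4$ and the groups $L^{(u)}$ and $B^{(u)}$, for all interior cones $uI$.

\begin{thm}\label{t:fp}
The group $\Lambda$ is finitely presented. If $g\in\Lambda$ fixes an adic point $p$, then $g$ is a product of elements of $\Lambda$ supported in $[0,p]$ and in $[p,1]$.
\end{thm}

\subsection{The presentation}
Choose finite generating sets for $L$ and $B$, the first containing $S\cup X$. Let $P$ be generated by $F_4$ and symbols $y^{(u)}$, where $y$ is one of these generators and $uI$ is interior. We impose the relations of $F_4$ and the following:
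\begin{enumerate}
\item[(R1)] $fy^{(u)}f^{-1}=y^{(v)}$ whenever $f\in F_4$ maps $uI$ affinely onto $vI$;
\item[(R2)] symbols on disjoint cones commute;
\item[(R3)] the identities below, each imposed inside every interior cone.
\end{enumerate}
To impose an identity inside $uI$ means to replace each $y^{(v)}$ by $y^{(uv)}$, and each $f\in F_4$ by $f^{(u)}$. The identities are these.
\begin{itemize}
\item The identification of $\sigma,\tau,\eta\in L$, and of generators of $F_4\le B$, with the corresponding elements of $F_4$.
\item For generators $y$ of $L$ and $h$ of $B$, and for $x\in X$: expressions of $y^{(0)},y^{(3)},x^{(1)},h^{(2)}$ as words in $L$, of $y^{(03)}$ as a word in $L_0$, and of $h^{(i)}$ as words in $B$ for $0\le i\le3$.
\item $s=\col(s)^{(0)}\Phi(s)^{(3)}$ for $s\in S_*$, and $\lambda(y)=\lambda(y)^{(0)}y^{(3)}$ for $y\in Y_0$.
\item The identities~\eqref{e:close}, the first identity of~\eqref{e:select}, and the finitely many extra relations of~\eqref{e:rel}.
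\end{itemize}
The group $F_4$ has finitely many orbits of interior cones and of disjoint pairs of them. The pointwise stabilizer of an interior cone is $F_4\times F_4$. So $P$ is finitely presented. All the relations hold in $\Lambda$, so $P$ surjects onto $\Lambda$.

\begin{lem}\label{l:hold}
For each interior cone $uI$, the relators of $L$ and of $B$ hold among the symbols $y^{(u)}$ in $P$.
\end{lem}
\begin{proof}
We compute in $P$. Let $w$ be the left side of~\eqref{e:close}. By (R2) and (R3),
\[1=w^{(u)}=\Big(\prod_{i\le t}(\col\Phi^iw)^{(u3^i0)}\Big)\,(\Phi^{t+1}w)^{(u3^{t+1})}.\]
The factors lie on disjoint cones. So the factor with $i=t$ commutes with every symbol inside $u3^t0I$.

Take $t$ to be a time at which the head reaches the floor, in state $\theta$. The computation in Lemma~\ref{l:col} is valid in $P$, and shows that this factor is the copy of $[v_t,\gamma]$ on the cell $(t,0)$. Let $U_i$ be the copy of $u_t$ on the node $\gamma^i\cdot\varnothing$ of this cell. Then the factor equals $U_0^{-1}U_1^2U_2^{-1}$. The three nodes are disjoint, so $U_0$ commutes with the copy of $F$ on its own node.

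As $u$ varies, this node takes every class. By (R1), $u_t^{(v)}$ commutes with $F^{(v)}$ for all interior $vI$. Comparing consecutive visits to the floor, we get the same conclusion for each printed word.

Let $r$ be a relator of $K$, and let $\hat r$ be obtained from $r$ by the substitution $x\mapsto\lambda(x^{(1)})$. By Proposition~\ref{p:fixed}, the word $r\form e$ is printed. Its copy on $vI$ equals $\hat r^{(v03)}$, which therefore commutes with $F^{(v)}$. Some element of $F$ maps $03I$ affinely onto $030I$, so $\hat r^{(v03)}=\hat r^{(v030)}$. On the other hand, (R3) gives
\[\hat r^{(v03)}=\hat r^{(v030)}\,r^{(v0331)}.\]
Thus $r^{(v0331)}=1$, and by (R1) the relator $r$ holds on every interior cone. By~\eqref{e:rel}, so do the relators of $L_0$. The inclusions $L^{(03)}\le L_0$ and $B^{(2)}\le L$, together with (R1), finish the proof.
\end{proof}

So $\ell^{(u)}$ and $h^{(u)}$ are well defined in $P$ for $\ell\in L$ and $h\in B$. If $f\in F_4$ satisfies $f(u\xi)=v\phi(\xi)$ for a chart $\phi$, then
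\begin{equation}\label{e:chart}
fh^{(u)}f^{-1}=(h^\phi)^{(v)}\quad\text{in }P.
\end{equation}
Indeed, write $\phi(\xi)=f'(u'\xi)$ with $f'\in F_4$. Then $h^\phi=f'h^{(u')}f'^{-1}$ in $B$, and $f^{-1}f'^{(v)}$ maps $vu'I$ affinely onto $uI$. Now apply (R1).

\subsection{A normal form}
\begin{proof}[Proof of Theorem~\ref{t:fp}]
Let $w=s_n\cdots s_1\in P$, where each $s_i$ lies in $F_4$, in some $L^{(v)}$, or in some $B^{(v)}$. A \emph{deep leaf} of $vI$ is a cone $vu2I$, where $u$ has no digit $2$.

Consider a cone whose successive images under the letters are each either inside or disjoint from the cone of the next letter. We say that it has
\begin{itemize}
\item \emph{type $B$} if each image inside the cone of a letter from $L^{(v)}$ lies in a deep leaf of $vI$;
\item \emph{type $L$} if all the images are cones, and each letter is either affine on the image or acts on it as in Lemma~\ref{l:local}. In the affine case, an image inside the cone of a letter from $L^{(v)}$ is required to lie in a deep leaf.
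\end{itemize}
Let $\xi$ be an address. If $\xi$ has infinitely many digits $2$, then so do its images, and all small cones around $\xi$ have type $B$. Otherwise, arbitrarily small cones around $\xi$ have type $L$, by Proposition~\ref{p:base}(2) and Lemma~\ref{l:local}. By compactness, $I$ has arbitrarily fine finite partitions into cones $uI$ of these types. Fix one, and assign a type to each piece. We take the two end pieces small, and regard them as having type $L$ and trivial labels below.

We claim that, in $P$,
\begin{equation}\label{e:nf}
s_i\cdots s_1=f_i\prod_uy_{u,i}^{(u)},\qquad f_i\in F_4,
\end{equation}
where $y_{u,i}\in B$ on pieces of type $B$, while on pieces of type $L$ we have $y_{u,i}\in L$ and $f_i$ is affine. Assume this for $i$. It suffices to write $s_{i+1}f_i=f_{i+1}\prod_uz_u^{(u)}$ in the same form. This is clear if $s_{i+1}\in F_4$. Otherwise the intervals $f_i(uI)$ contained in the cone $vI$ of $s_{i+1}$ partition that cone.

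Suppose that $s_{i+1}=h^{(v)}$ with $h\in B$. Since $h$ preserves classes, some $f\in F_4$ agrees with $h$ at the endpoints of the intervals, and also on the intervals of type $L$, where $h$ is affine. By Proposition~\ref{p:base}(3) and (4), $f^{-1}h$ is a product of elements $z_u^{\phi_u}$ with $z_u\in B$. Here $\phi_u$ is the chart defined by $f_i(u\xi)=v\phi_u(\xi)$, and $z_u=1$ for type $L$. Now~\eqref{e:chart} gives the required form.

Suppose that $s_{i+1}=\ell^{(v)}$ with $\ell\in L$. Each interval of the partition of $vI$ lies in a node, lies in a leaf, or is a cone $vdI$ of type $L$ with $d\in D$. Consequently there is an identity in $L$ of the form
\[\ell=f\prod_d\ell_d^{(d)}\prod_{d'}k_{d'}^{(d'1)}h_{d'}^{(d'2)},\qquad f\in F,\ \ell_d\in L,\ k_{d'}\in K,\ h_{d'}\in B.\]
Here $d$ indexes the cones of the third kind, and $d'$ runs over the finitely many elements of $D$ having no $d$ as a prefix. By Lemma~\ref{l:hold} and (R3), this identity holds inside $vI$ in $P$.

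Treat each $h_{d'}$ as in the preceding paragraph. Treat each $k_{d'}$ by repeating the present step on its node, unless that node is already an interval of the partition. This process terminates, since each interval is a cone or lies in a deep leaf. The resulting elements of $F_4$ can be moved to the left by (R1). This proves~\eqref{e:nf}.

Suppose now that $w$ acts trivially. Then $f_n$ preserves each piece, so $f_n=\prod_uf_u^{(u)}$ with $f_u\in F_4$. On pieces of type $L$, we get $f_u=1$ and $y_{u,n}=1$. On pieces of type $B$, we get $f_uy_{u,n}=1$ in $B$. Hence $w=1$ in $P$, and $P\cong\Lambda$.

For the last assertion, take $p$ to be an endpoint of the partition. Then $f_n$ fixes $p$, and~\eqref{e:nf} gives the factorization.
\end{proof}

\section{Chain groups and simple groups}
Let $\Lambda_c\le\Lambda$ be the subgroup of elements compactly supported in $(0,1)$. It is CO--transitive, and $\Lambda_c'$ contains a copy of $G$ by Proposition~\ref{p:base}.

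For a group $H$, write $H_J$ for the subgroup of elements supported in $J$. Suppose that $J$ lies in the interior of an interior cone $uI$. By Lemma~\ref{l:shrink}, $\Lambda_J$ is contained in $\Lambda^{(u)}\cong\Lambda$. After a conjugation by $F_4$, this applies to any compact $J\subset(0,1)$. So each $\Lambda_J$ lies in a finitely presented subgroup of $\Lambda_c$.

\begin{lem}\label{l:ab}
Let $\Gamma$ be $\Lambda_c$, or $\Lambda_c\times\Lambda_c$ acting on two disjoint open intervals. If $\Gamma'\le H\le\Gamma$ and $J$ is compact, then the inclusion $H_J\to H$ factors through a finitely presented group.
\end{lem}
\begin{proof}
Let $\Gamma_1\le\Gamma$ be finitely presented and contain $H_J$. Choose a finite--index subgroup $\Gamma_2\le\Gamma_1$ which contains $\Gamma_1\cap H$ and has a free abelian image $A$ in $\Gamma/H$. Lift a basis of $A$ to $\Gamma$. After conjugating the lifts, we may assume that their supports are disjoint from each other and from that of $\Gamma_1$. They define a homomorphism $\nu\colon A\to\Gamma$. Then $g\mapsto g\,\nu(gH)^{-1}$ is a homomorphism $\Gamma_2\to H$ which is the identity on $H_J$.
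\end{proof}

\subsection{The $3$--chain group}
\begin{proof}[Proof of Theorem~\ref{t:main}, $(1)\Rightarrow(2)$]
The group $F_4$ is conjugate to the group of PL homeomorphisms of $\R$ which are translations by multiples of $3$ near $\pm\infty$. In this model, let $a(x)=x+3$. Let $b$ be the identity on $(-\infty,0]$, equal $a$ on $[3,\infty)$, and have slopes $4,1,4$ on $[0,3]$ with breakpoints $3/4$ and $11/4$.

The restriction of $b$ to $[0,3]$ induces a map of degree two on $\R/3\Z$. On the part of slope $1$ this map is $x\mapsto x-3/4$, so its fourth iterate is expanding. It is therefore conjugate to the doubling map. After a change of coordinate on $\R$, we may thus assume that $\Lambda$ contains the standard $F=\form{a,b}$.

Take a finitely generated $\Lambda_1\le\Lambda_c$ which contains $\Lambda_J$ for some nondegenerate interval $J$. Conjugate its generators by elements of $F$ into disjoint subintervals of $(1/4,1/2)$, and let $g$ be the product of these conjugates. By (C1), $C=\form{F,g}$ is a minimal $3$--chain group. By Lemma~\ref{l:comm} it contains $\Lambda_1'$, and hence, conjugating by $F$, it contains $\Lambda_c'$. The group $\Lambda_c'$ is perfect by (C3), so $G$ embeds into $C'$.

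It remains to present $C$. Let $C_1=\form{F_{[0,1]},g}$. By Lemma~\ref{l:ab} with $H=C\cap\Lambda_c$, the inclusion $C_1\to C$ factors through a finitely presented group. So finitely many relations of $C$ imply all the relators of $C_1$. Add the relations of $F$, and the relations saying that $g$ commutes with the pointwise stabilizer of $[1/4,1/2]$ in $F$. This stabilizer is finitely generated.

Any relator of $C$ is a product of $F$--conjugates of $g^{\pm1}$ and a compactly supported element of $F$. After a conjugation by $F$, the supporting intervals of all factors lie in $(0,1)$. Each conjugating element then agrees on $[1/4,1/2]$ with an element of $F_{[0,1]}$, and our relations allow us to replace it by that element. The relator has become a relator of $C_1$. Hence $C$ is finitely presented.
\end{proof}

\subsection{Recovering a computable order}
The implication $(2)\Rightarrow(3)$ is trivial.

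\begin{proof}[Proof of Theorem~\ref{t:main}, $(3)\Rightarrow(1)$]
It suffices to order a recursively presented minimal chain group $C=\form{f_1,\dots,f_n}$ with support $\R$. By (C2), a word is nontrivial exactly when $[f_1,f_2]$ lies in its normal closure. So $C$ has a solvable word problem, as in Kuznetsov's theorem.

Write $\supp f_1=(-\infty,p)$ and $\supp f_n=(q,\infty)$. The elements $gf_1g^{-1}$ and $hf_nh^{-1}$ commute exactly when $g(p)\le h(q)$, so this inequality is decidable. By minimality, $g(p)<g'(p)$ holds exactly when $g(p)\le h(q)<g'(p)$ for some $h$. So the strict order on the dense orbit $Cp$ is r.e. All intervals below have endpoints in $Cp$.

Fix $1\ne u\in C'$. Take a compact interval $J\supseteq\supp u$ such that only $f_1$ moves points to the left of $J$, and only $f_n$ moves points to its right. By (C2), choose $u_i\in C'$ agreeing with $f_i$ on $J$, and let $Q=\form{u,u_1,\dots,u_n}$.

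A path of generators which leaves $J$ returns through the point from which it left. So the $Q$--orbit of $z=\sup\supp u$ contains $Cz\cap J$, which is dense in $J$. An element centralizing $Q$ fixes $z$, and is therefore trivial on $J$.

Given $g\in C$ and an interval $U$, we can now find a subinterval of $U$ on which $g(x)-x$ has a known constant sign in $\{-,0,+\}$. To do so, search for one of two certificates. The first is an interval in $U$ which $g$ moves off itself. The second is an $h$ such that $h(J)\subseteq U$ and $g$ centralizes $hQh^{-1}$. The search ends: if $g$ is trivial on $U$, then some $h$ moves the support of $Q$ into $U$.

Enumerate the intervals as $U_1,U_2,\dots$. For each $k$, apply this procedure successively to all the elements of $C$, producing nested closed intervals in $U_k$. Let $x_k$ be a point of their intersection. The points $x_k$ are dense, and the sign of $g(x_k)-x_k$ is computable from $g$ and $k$. Declare $g\ne1$ positive if its first nonzero sign is $+$. This is a computable left order.
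\end{proof}

\subsection{The circle}
\begin{proof}[Proof of Theorem~\ref{t:circle}]
Let $T_4$ be the group of PL homeomorphisms of $S^1=\R/\Z$. Its commutator subgroup has finite index~\cite{Br87}. Put $Q=\form{T_4,\Lambda}$. Then $Q'$ contains $G$, and we show that $Q'$ is simple and finitely presented.

Let $O$ be the set of points whose expansion ends in $1212\cdots$. It is disjoint from $\cA\cC\cup\cA\omega$. So $Q$ preserves $O$ and is affine near its points. The group $T_4$, and hence $Q'$, has finitely many orbits on $O^3$.

For $x\in O$, let $\Gamma_x$ consist of the elements of $Q$ which are trivial near $x$. Let $\Gamma_x^0\le\Gamma_x$ be generated by the elements $fgf^{-1}$, where $f\in T_4$ and $g\in\Lambda$ is supported in a compact interval $J\subset(0,1)$ with $x\notin f(J)$.

Each $g\in\Lambda_c$ can be made trivial near $x$ by multiplying with an element of $F_4$, and can then be cut near $x$ by Theorem~\ref{t:fp}. So $g\in T_4\Gamma_x^0$. The property of lying in $T_4\Gamma_x^0$ for all $x\in O$ passes to products. Hence $Q=T_4\Gamma_x^0$, and so $\Gamma_x=\Gamma_x^0$.

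By Lemma~\ref{l:shrink}, it follows that the elements of $Q$ supported in a closed proper arc form a $T_4$--conjugate of some $\Lambda_J$. By Theorem~\ref{t:fp}, an element trivial near two points of $O$ is a product of elements supported on the two complementary arcs. Thus the proof of Lemma~\ref{l:ab} applies to $\Gamma_x$ and to $\Gamma_x\cap\Gamma_y$.

Each $\Gamma_x'$ is simple by (C3), and any two of these groups intersect nontrivially. The group $Q$ is generated by elements supported in arcs of length at most $1/4$, and any two such elements lie in a common $\Gamma_x$. So the groups $\Gamma_x'$ generate $Q'$. A nontrivial normal subgroup of $Q'$ meets some $\Gamma_x'$, as one sees by taking a commutator with an element of small support. Hence $Q'$ is simple.

Let $x\ne y$ in $O$, and choose $t\in T_4'$ having both as attracting fixed points. Put $H=Q'\cap\Gamma_x\cap\Gamma_y$. Then $H$ is the union of the groups $t^kH_Jt^{-k}$ for a suitable compact $J$. By Lemma~\ref{l:ab}, $H_J$ lies in a finitely generated subgroup of $H$. The germs at $x$ and $y$ form a subgroup of $\Z^2$. So the stabilizer of $(x,y)$ in $Q'$ is finitely generated.

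Now put $H=Q'\cap\Gamma_x$, and choose a closed arc $J$ avoiding $x$ whose images under positive powers of $t$ increase to $S^1\setminus\{x\}$. By Lemma~\ref{l:ab}, for large $k$ the endomorphism of $H_J$ given by conjugation with $t^{-k}$ factors as $\beta\alpha$ through a finitely presented group. The mapping tori of $\beta\alpha$ and $\alpha\beta$ are isomorphic (cf.~\cite[Section 2]{OA2}), and the second is finitely presented. The first is $\form{H,t^k}$. It has finite index in the stabilizer of $x$ in $Q'$, because the group of germs at $x$ is cyclic.

Thus $Q'$ acts on the contractible complex of tuples in $O$ with finitely presented vertex stabilizers, finitely generated edge stabilizers, and finitely many orbits of cells of dimension at most two. By Brown's criterion~\cite{Br84}, $Q'$ is finitely presented.
\end{proof}

\end{document}
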